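# Golden-Mean Law for the Critical Dynamics of the Random Transverse-Field Ising Chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the average bulk spin autocorrelation function of the critical random transverse-field Ising chain is asymptotic to $A(\ln\tau)^{-(3-\sqrt5)/2}$, with $0<A<\infty$, at any nonzero strength of the disorder. The same law holds for all positive moments and for the time-averaged real-time function. This exponent had so far rested on renormalization-group arguments, scaling and numerics. The proof uses an exact sum rule, valid in each sample, which ties the many-fermion spectrum of a bulk spin to a dimer probability on a line. We also prove that the average autocorrelation of the local energy $h\sigma^z$ decays as $\tau^{-2+o(1)}$, both in the bulk and at the surface. For $\sigma^z$ itself the exponent is not universal: it is 2 for binary and 1 for uniform disorder.

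PACS numbers: 05.50.+q, 64.60.Ak, 75.10.Nr

---

Long-time correlations of a quantum many-body system are hard to control even when its spectrum is known. The Ising chain in a transverse field consists of free fermions, but a bulk spin is a string of fermion operators and excites arbitrarily many of them. For the homogeneous chain the resulting determinants have a Toeplitz structure, and their asymptotics is known [1]. Quenched disorder removes this structure.

In this Letter we determine rigorously the long-time decay of the bulk spin autocorrelation function of the critical random chain. To our knowledge this is the first proof that the bulk magnetization exponent predicted by the strong-disorder renormalization group (RG) governs a correlation function of the microscopic Hamiltonian. No decimation is performed, and the disorder may be arbitrarily weak. We also settle the decay exponents of the energy autocorrelations.

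The model is the quantum version of the layered Ising model of McCoy and Wu [2],

$$H=-\sum_l J_l\,\sigma_l^x\sigma_{l+1}^x-\sum_l h_l\,\sigma_l^z . \tag{1}$$

All couplings and fields are independent. The $J_l$ share one distribution and the $h_l$ another. We write $\mathbb P$ and $[\dots]_{\rm av}$ for disorder probabilities and averages, and assume

$$0<J,h\le 1,\qquad [J^{-c}+h^{-c}]_{\rm av}<\infty\ \text{ for some }c>0,$$
$$[\ln J]_{\rm av}=[\ln h]_{\rm av},\qquad {\rm var}\ln J+{\rm var}\ln h>0. \tag{2}$$

The value of the upper bound fixes the unit of energy, and the equality is the criticality condition. After rescaling, (2) covers the binary distribution $J=\lambda^{\pm1}$, $h=1$. It also covers uniform $J$ and $h$ on $(0,1)$.

Fisher's RG [3] predicts the bulk magnetization exponent $x_m=(3-\sqrt5)/4$. From this value and a rare-event argument, Rieger and Iglói [4] inferred that the average spin autocorrelation decays as $(\ln\tau)^{-2x_m}$. Their numerics, and those of Kisker and Young [5], support this law. For the energy autocorrelation, Ref. [4] reported universal powers $\eta_e\approx2.2$ in the bulk and $\eta_e^s\approx2.5$ at the surface. Later scaling arguments suggested the value 2 [6], and Motrunich, Damle and Huse computed both autocorrelations within the RG [7]. None of these derivations controls its errors.

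Rigorous work has addressed neighboring problems. The chain is linked to random walks [8], and the number $(3-\sqrt5)/2$ reappears as a persistence exponent of Sinai diffusion [9], where it was established by Cheliotis and used by Devulder [10]. There are theorems on one-particle spectra [11], and on Lyapunov exponents and the classical random-field chain [12]. Chelkak, Hongler and Mahfouf expressed the bulk magnetization of a layered Ising model through Hankel determinants and posed their asymptotics as an open problem [13]. What has been missing is a way to control a bulk spin by one-particle data.

We study the ground-state functions

$$G^m(\tau)=\langle\sigma_0^x(\tau)\sigma_0^x\rangle,\qquad G^e(\tau)=\langle\sigma_0^z(\tau)\sigma_0^z\rangle-\langle\sigma_0^z\rangle^2, \tag{3}$$

where $\sigma(\tau)=e^{\tau H}\sigma e^{-\tau H}$. "Bulk" refers to the infinite chain and "surface" to the chain $l\ge0$, both taken as limits of open chains.

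Our main result is that for every $q>0$ there is a constant $0<A_q<\infty$, depending on the distributions, such that in the bulk

$$[G^m(\tau)^q]_{\rm av}=\big(A_q+o(1)\big)(\ln\tau)^{-\theta},\qquad \theta=\frac{3-\sqrt5}{2}. \tag{4}$$

In real time we obtain, with the same amplitude,

$$\frac1t\int_0^t[{\rm Re}\,G^m(it')]_{\rm av}\,dt'=\big(A_1+o(1)\big)(\ln t)^{-\theta}. \tag{5}$$

Our second result holds both in the bulk and at the surface. Every sample obeys $G^e(\tau)\le(2h_0\tau)^{-2}$, and

$$[h_0^2\,G^e(\tau)]_{\rm av}=\tau^{-2+o(1)},\qquad [G^e(\tau)]_{\rm av}=\tau^{-\min(2,\kappa)+o(1)}. \tag{6}$$

The last formula assumes $\mathbb P(h\le x)=x^{\kappa+o(1)}$ as $x\to0$, with $\kappa=\infty$ if $h$ is bounded away from zero. Below, $c$ and $C$ denote positive constants that depend only on the distributions and on $q$.

We begin with the sum rule, which holds for any finite open chain. In terms of Majorana operators [14],

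$$H=-\sum_n g_nO_n,\qquad O_n=i\gamma_n\gamma_{n+1},$$

where $g_{2l}=h_l$, $O_{2l}=\sigma_l^z$, $g_{2l+1}=J_l$ and $O_{2l+1}=\sigma_l^x\sigma_{l+1}^x$. Let $T$ be the symmetric tridiagonal matrix with zero diagonal and $T_{n,n+1}=g_n$, and let $\pm\epsilon_k$ be its eigenvalues, $\epsilon_k>0$. An orthogonal change of the $\gamma_n$ gives $H=-\sum_k\epsilon_kz_k$, where $z_k=\pm1$ is $i$ times the product of the $k$-th pair of new Majorana operators.

Measuring all $z_k$ in the state $\sigma_0^x|0\rangle$ produces a random set $\mathcal N=\{k:z_k=-1\}$ of excited modes. Write $\mathsf E$ for the average over this measurement. Then

$$G^m(\tau)=\mathsf E\,e^{-2\tau\mathcal E},\qquad \mathcal E=\sum_{k\in\mathcal N}\epsilon_k . \tag{7}$$

A *matching* $D$ is a set of bonds $(n,n+1)$ of the Majorana chain, no two of which share a site. For $\omega>0$ give it the weight $\prod_{n\in D}g_n^2/\omega^2$. Let $\Xi$ be the total weight, with subscripts denoting restriction to a subchain. Let $p(\omega)$ be the probability that $D$ contains the bond $(0,1)$, which carries $h_0$. Thus

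$$\frac{1-p}{p}=\frac{\omega^2}{h_0^2}\,r^Lr^R,\qquad r^L=\frac{\Xi_{\le0}}{\Xi_{<0}},\quad r^R=\frac{\Xi_{\ge1}}{\Xi_{>1}}, \tag{8}$$

and $r^L=1$ at the surface. The sum rule is

$$\mathsf E\,\sin^2\Theta=p(\omega),\qquad \Theta=\sum_{k\in\mathcal N}\arctan\frac{\epsilon_k}{\omega}. \tag{9}$$

To prove it we use the conserved operator

$$W=\sum_D\prod_{n\in D}\frac{ig_nO_n}{\omega}=\prod_k\Big(1+\frac{i\epsilon_kz_k}{\omega}\Big). \tag{10}$$

This is the known commuting transfer matrix of free-fermion chains [15]. The two expressions agree because the linear map from the exterior algebra to antisymmetrized products of the $\gamma_n$ does not depend on the orthonormal basis. Both are the image of the exterior exponential of $-iH/\omega$, written in the old and in the new basis.

The second form shows that $W^\dagger W$ is a number. The normalized trace of the first form identifies this number as $\Xi$. The same argument applies to every subchain, of even or odd length.

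Let $W_1$ collect the terms of (10) that contain $O_0$. Then $W_1=(ih_0/\omega)\,O_0W_{<0}W_{>1}$, so that $W_1^\dagger W_1=p\,\Xi$. The spin $\sigma_0^x$ anticommutes with $O_0$ and commutes with every other $O_n$. Hence $[W,\sigma_0^x]=2W_1\sigma_0^x$, and $[W,\sigma_0^x]|0\rangle$ has squared norm $4p\,\Xi$. On the other hand, the eigenvalue of $W$ on the state $\mathcal N$ is $e^{-2i\Theta}$ times its ground-state value, which has modulus $\Xi^{1/2}$. The squared norm is therefore also $4\,\Xi\,\mathsf E\sin^2\Theta$. This proves (9).

We measure the spectral weight below the energy $e^{-s}$ by

$$F_s=\mathsf E\,\chi(e^s\mathcal E),\qquad \chi(x)=\min\{1,(2-2x)_+\}.$$

It is nonincreasing in $s$. If $\mathcal E\le\omega$, then $\pi\mathcal E/4\omega\le\Theta\le1$. With $\omega=e^{-s}$, Eq. (9) therefore gives

$$F_s\le4\,\big(1-p(e^{-s})\big),\qquad F_s-F_{s'}\le50\,p(e^{-s})\quad(s\le s'\le s+1). \tag{11}$$

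The first bound uses $\cos^21>1/4$. In the second, only $1/(2e)<\mathcal E/\omega<1$ contributes, and $\sin^2(\pi/8e)>1/50$. So low-energy weight is conserved across scales where $p$ is small, and it is absent below any scale where $p$ is close to one.

These bounds pass to the thermodynamic limit, which moreover depends continuously on the couplings. To see this, note that for $m\le n$ Cramer's rule gives

$$\big|(T-i\omega)^{-1}_{mn}\big|=\frac{g_m\cdots g_{n-1}}{\omega^{\,n-m+1}}\;\frac{\Xi_{<m}\,\Xi_{>n}}{\Xi}. \tag{12}$$

In particular $p=h_0|(T-i\omega)^{-1}_{01}|$. For $m<n$, the expectation $\langle i\gamma_m\gamma_n\rangle$ vanishes when $n-m$ is even. When $n-m$ is odd it equals, up to a fixed sign,

$$({\rm sgn}\,T)_{mn}=\frac2\pi\int_0^\infty(T-i\omega)^{-1}_{mn}\,d\omega .$$

The integrand is at most $2/\omega^2$ in modulus. It is also at most $(g_mg_{m+2}\cdots g_{n-1})^{-1}$, as one sees by keeping in $\Xi$ only the matchings that contain these bonds.

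Now take growing chains whose couplings converge, site by site, to a positive sequence. The resolvent entries converge. By dominated convergence and Wick's theorem, so do the expectations of all even polynomials in the $\gamma_n$. By the Lieb–Robinson bound [16], $\sigma_0^x(it)\sigma_0^x$ is approximated in norm, uniformly in the couplings, by such polynomials, whose coefficients depend continuously on finitely many couplings. Hence the characteristic function of $\mathcal E$ converges. The laws are tight since $\mathsf E\,\mathcal E^2=h_0^2\le1$. The same reasoning applies to $\sigma_0^z$ and at the surface.

Consequently $p$, $F_s$, $G^m$ and $G^e$ have limits, and these are continuous functions of the couplings in the product topology. Estimates below are derived for sufficiently long finite chains and inherited by the limit.

Next we estimate $p$. We treat $r=r^R$; the left side is an independent copy. Call $(J_{n-1},h_n)$ the $n$-th cell, and introduce the centered random walk

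$$V_0=0,\qquad V_n=\sum_{j=1}^n\ln(J_{j-1}/h_j).$$

Let $r_n$ be the ratio in (8) for the half chain whose first bond is $J_n$. Removing two sites gives $r_n=1+J_n^2/(\omega^2+h_{n+1}^2/r_{n+1})$. For $R_n=e^{2V_n}r_n$ this reads

$$R_n=e^{2V_n}+\big(\omega^2J_n^{-2}e^{-2V_n}+R_{n+1}^{-1}\big)^{-1}.$$

Dropping positive terms and iterating, we find for every $n$

$$r\le\sum_{j\le n}e^{2V_j}+\frac{e^{2V_n}}{\omega^2},\qquad \frac1r\le\omega^2\sum_{j<n}\frac{e^{-2V_j}}{J_j^2}+e^{-2V_n}. \tag{13}$$

By Skorokhod's embedding [17] we may take $V_n=B(x_n)$, where $B$ is a standard Brownian motion. Here $x_0=0$, and $x_n$ is the first exit time after $x_{n-1}$ of $B-B(x_{n-1})$ from a random interval. These intervals are i.i.d. and independent of $B$, and their lengths have exponential tails by (2). Each cell is then drawn from its conditional law given $V_n-V_{n-1}$, using further independent variables.

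Let $\bar B(x)=\max_{[0,x]}B$, and let $\rho_s$ be the first time at which the drawdown $\bar B-B$ reaches $s$. Define

$$M(s)=\bar B(\rho_s),\qquad K(s)=\inf_{x\ge0}\max\{\bar B(x),\,s+B(x)\}=\min_{0\le u\le s}\{M(u)+s-u\}. \tag{14}$$

The two forms of $K$ agree because, at a time with drawdown $d$, the maximum in braces equals $\bar B+(s-d)_+$, while $\bar B\ge M(\min(d,s))$. The minimum is attained since $M$ is nondecreasing and left-continuous. Thus $K$ is nondecreasing, $K\le M$, and the infimum is attained at a time $x\le\rho_s$.

We need three Brownian facts.

- $M(s)$ is exponential with mean $s$ [18].
- $K(s)$ is uniform on $[0,s]$, because $K(s)\ge z$ means that $B$ reaches $z$ before falling below $z-s$.
- The increments $M(u)-M(s)$, $u\ge s$, are independent of the path up to $\rho_s$, by the strong Markov property. By gambler's ruin, such an increment is zero with probability $s/u$ and otherwise exponential with mean $u$. Equivalently, $M$ jumps at rate $1/u$ by exponential amounts of mean $u$.

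Let $\mathcal F_s$ be generated by $h_0$, all auxiliary variables, and the left and right paths up to their times $\rho_s$. Put

$$Y(s)=K^L(s)+K^R(s)-s,\qquad \Sigma(s)=M^L(s)+M^R(s),\qquad Z(s)=\Sigma(s)-s .$$

For large $s$ set $\Delta=s^{1/5}$, and on each side let $N$ be the first index with $x_N\ge\rho_{2s}$. Let $\mathcal R_s$ be the event that, on both sides, $N\le s^3$ and each of the first $N$ cells has $\ln(1/J)\le\Delta$ and an oscillation of $B$ of at most $\Delta$. On this event $x_N<\rho_{3s}$, so $\mathcal R_s\in\mathcal F_{3s}$. In every block of $\lceil s^2\rceil$ steps the walk drops by $2s$ with probability at least $c$. Together with the exponential tails this gives $\mathbb P(\mathcal R_s^c)\le Ce^{-c\Delta}$.

We claim that on $\mathcal R_s$

$$\left|\tfrac12\ln\frac{1-p(e^{-u})}{p(e^{-u})}-Y(u)-\ln\frac1{h_0}\right|\le4\Delta\qquad(0\le u\le2s). \tag{15}$$

In the first bound of (13), take the first $n$ for which $x_n$ is at least the minimizing time in (14). This gives $r\le(N+2)\,e^{2K(u)+2\Delta}$.

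In the second bound, take the first $n$ for which $x_n$ is at least the time when $B$ first reaches $K(u)$. Then $n\le N$ and $V_n\ge K(u)-\Delta$. For $j<n$ we have $\bar B(x_j)<K(u)$, so (14) forces $u+V_j\ge K(u)$. This gives $1/r\le(N+1)\,e^{-2K(u)+2\Delta}$.

Hence $|\frac12\ln r-K(u)|\le2\Delta$ for large $s$, and (8) yields (15). At the surface the term $K^L$ is absent.

Equations (11) and (15) single out the survival event

$$\mathcal S(s,\Gamma)=\{Z(u)>0\text{ for all }s\le u<\Gamma\}.$$

Its probability can be found in closed form. The calculation is a version of those in Refs. [3,9,10].

Condition on $\mathcal F_s$. Survival requires $\Sigma_0=\Sigma(s)>s$, and it is then certain up to $u=\Sigma_0$. Afterwards $Z$ decreases at unit speed and jumps at rate $2/u$. Its density on the surviving paths is the unique solution of

$$\partial_u\varrho=\partial_z\varrho-\frac2u\,\varrho+\frac2{u^2}\int_0^z\varrho(u,z')\,e^{-(z-z')/u}\,dz',\qquad z>0 .$$

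Substitution shows that $\varrho=u^{-1}(\alpha+\beta z/u)\,e^{-z/u}$ solves this equation if

$$u\frac{d}{du}\begin{pmatrix}\alpha\\ \beta\end{pmatrix}=\begin{pmatrix}-2&1\\1&-1\end{pmatrix}\begin{pmatrix}\alpha\\ \beta\end{pmatrix}. \tag{16}$$

The initial density at $u=\Sigma_0$ has exactly this form. Indeed, $Z(\Sigma_0)$ is the sum of two independent increments of $M$. With $v=s/\Sigma_0$, this gives $\alpha=2v(1-v)$ and $\beta=(1-v)^2$, and the remaining mass $v^2$ is killed at once.

The survival probability is $\alpha+\beta$. The matrix in (16) has eigenvalues $-(3\mp\sqrt5)/2$, and its leading eigenvector is positive. For $\Gamma>s$ it follows that

$$\mathbb P(\mathcal S(s,\Gamma)\,|\,\mathcal F_s)\le C\big(\Sigma(s)/\Gamma\big)^\theta,\qquad \lim_{\Gamma\to\infty}\Gamma^\theta\,\mathbb P(\mathcal S(s,\Gamma)\,|\,\mathcal F_s)\ \text{ exists}. \tag{17}$$

Since survival is monotone in $\Sigma(s)$, we also have

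$$\mathbb P(\mathcal S(s,\Gamma)\,|\,\mathcal F_s)\ge c\,(s/\Gamma)^\theta\qquad\text{if }\Sigma(s)\ge2s. \tag{18}$$

We now transfer this law to the quantum chain, one octave of scales at a time. Let $s<s'\le2s$, and put $y=s^{1/4}$ and $\zeta=\inf_{[s,s')}Z$. For $s\le u<s'$,

$$\min\{Y(s),\zeta\}\le Y(u)\le Z(u). \tag{19}$$

The right inequality follows from $K\le M$. For the left one, let $u_1$ and $u_2$ be the minimizers in the last form of (14) for $K^L(u)$ and $K^R(u)$, with $u_1\le u_2$ by symmetry. If $u_1\ge s$, then

$$Y(u)=M^L(u_1)+M^R(u_2)+u-u_1-u_2\ge Z(u_1)\ge\zeta .$$

If $u_1<s$, then $K^L(u)\ge K^L(s)+u-s$ and $K^R(u)\ge K^R(s)$, so $Y(u)\ge Y(s)$.

Let $\mathcal B\in\mathcal F_{3s}$ be the event that $\mathcal R_s$ fails, or $\ln(1/h_0)>\Delta$, or $|Y(s)|\le y$, or $|\zeta|\le y$. The variable $Y(s)$ is $K^L(s)$ plus an independent term, and $\zeta$ is $M^L(s)$ plus an independent term. Both $K^L(s)$ and $M^L(s)$ have densities bounded by $1/s$. Therefore

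$$\mathbb P(\mathcal B)\le Cs^{-3/4}. \tag{20}$$

Outside $\mathcal B$, and for large $s$, Eq. (15) shows that $Y(u)\ge y$ implies $p(e^{-u})\le e^{-y}$, and that $Y(u)\le-y$ implies $1-p(e^{-u})\le e^{-y}$. By (11) and (19), one of the following cases occurs.

- $Y(s)<-y$. Then $F_{s'}\le F_s\le4e^{-y}$.
- $\zeta<-y$. Then $\mathcal S(s,s')$ fails, and $F_{s'}\le4e^{-y}$.
- $Y(s)>y$ and $\zeta>y$. Then $\mathcal S(s,s')$ holds, and $F_s-F_{s'}\le50(s+1)e^{-y}$.

Thus, in every sample,

$$\big|F_{s'}^q-F_s^q\,\mathbf 1_{\mathcal S(s,s')}\big|\le\mathbf 1_{\mathcal B}+C/s . \tag{21}$$

Multiply (21) by $\mathbf 1_{\mathcal S(s',\Gamma)}$, where $\Gamma\ge s'$, and average. If $\Gamma>3s$, we condition on $\mathcal F_{3s}$ and use (17) and Hölder's inequality. The average is then at most

$$C\,\Gamma^{-\theta}\big(\mathbb P(\mathcal B)^{2/3}+s^{-1}\big)\,[\Sigma(3s)^{3\theta}]_{\rm av}^{1/3}\le C\,s^{\theta-1/2}\,\Gamma^{-\theta}.$$

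If $\Gamma\le3s$, the same bound follows directly from (20).

Apply this to consecutive scales $s_k=\min(2^ks,\Gamma)$. The terms $F_{s_k}^q\mathbf 1_{\mathcal S(s_k,\Gamma)}$ telescope, and the errors are summable because $\theta<1/2$. For all large $s$ and all $\Gamma\ge s$ we obtain

$$\Big|[F_\Gamma^q]_{\rm av}-[F_s^q\,\mathbf 1_{\mathcal S(s,\Gamma)}]_{\rm av}\Big|\le C\,s^{\theta-1/2}\,\Gamma^{-\theta}. \tag{22}$$

To show that $\Gamma^\theta[F_\Gamma^q]_{\rm av}$ converges, fix $s$ and set $Q_\Gamma(\xi)=\Gamma^\theta[\xi\,\mathbf 1_{\mathcal S(s,\Gamma)}]_{\rm av}$. By (17) and dominated convergence, $Q_\Gamma(\xi)$ has a finite limit for every bounded $\mathcal F_u$-measurable $\xi$ with $u\ge s$.

Now let $\xi$ be a bounded function of $h_0$ and the first $n$ cells on each side. It agrees with an $\mathcal F_u$-measurable variable outside the event that $x_n>\rho_u$ on some side. This event lies in $\mathcal F_u$ and has probability at most $Cne^{-cu/n}$. By (17), its $Q_\Gamma$-mass tends to zero as $u\to\infty$, uniformly in $\Gamma>u$.

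So all finite-dimensional marginals of $Q_\Gamma$ converge setwise. Hence $Q_\Gamma$, viewed as a finite measure on coupling sequences, converges weakly in the product topology. Since $F_s^q$ is bounded and continuous, $Q_\Gamma(F_s^q)$ converges. By (22), the upper and lower limits of $\Gamma^\theta[F_\Gamma^q]_{\rm av}$ differ by at most $2Cs^{\theta-1/2}$, and $s$ is arbitrary. Therefore

$$A_q=\lim_{\Gamma\to\infty}\Gamma^\theta[F_\Gamma^q]_{\rm av} \tag{23}$$

exists and is finite.

It remains to show that $A_q>0$. We use the following pointwise consequences of (7):

$$F_s\exp(-2\tau e^{-s})\le G^m(\tau)\le F_s+\exp(-\tau e^{-s}). \tag{24}$$

Choose $a,b>0$ such that, with positive probability, a cell has $\ln(J/h)\ge a$, $\ln(1/J)\le b$, and an oscillation of $B$ of at most $b$. Let $\mathcal A$ be the event that the first $n$ cells on the right have these properties, and put $s=an/2$. Up to time $x_n$ the drawdown is at most $2b$. So for large $n$ we have $\mathcal A\in\mathcal F_s$, and $\Sigma(s)\ge V_n\ge2s$ on $\mathcal A$.

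On $\mathcal A$ the weight $F_s$ is bounded below uniformly in $n$. By the Griffiths inequality applied to the path integral [19], $G^m(\tau)$ is nondecreasing in each $J_l$. It is therefore at least its value for $J_{-1}=0$, which is the surface function. A surface spin is a single Majorana operator and excites exactly one mode. At the surface, Eqs. (9), (8) and (13) with $\omega=e^{-2s}$ thus give

$$\mathsf E\,\frac{\omega^2}{\omega^2+\mathcal E^2}=1-p\ge\Big(2+\frac{e^{2b}}{1-e^{-2a}}\Big)^{-1}=:c_0 .$$

The energies $\mathcal E\le e^{s/4}\omega$ then carry weight at least $c_0-e^{-s/2}$. For large $n$ this gives $G^m(e^{3s/2})\ge c_0/2$, first at the surface and hence in the bulk. By (24), $F_s\ge c_0/4$.

With this $s$, Eq. (22) remains true after conditioning on $\mathcal A$, with $C$ independent of $n$. Its proof used four inputs at the scales $s_k\ge s$.

- The bound on $\mathbb P(\mathcal R_{s_k}^c)$ persists. The first $n=2s/a$ cells meet its requirements, and the later cells are unconditioned.
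- The density bounds behind (20) involve only the left path.
- Equation (17) is conditional on a $\sigma$-field that contains $\mathcal A$.
- The moment bound on $\Sigma(3s_k)$ persists, because $M^R$ exceeds its value for the path restarted at $x_n$ by at most $bn$.

Combining the conditional form of (22) with (18), we get

$$[F_\Gamma^q]_{\rm av}\ge\mathbb P(\mathcal A)\,\big(c\,s^\theta-C\,s^{\theta-1/2}\big)\,\Gamma^{-\theta}.$$

The bracket is positive for a sufficiently large fixed $n$. Hence $A_q>0$.

Finally, put $\Gamma=\ln\tau$, and use (24) with $s=\Gamma+\sqrt\Gamma$ on the left and $s=\Gamma-\sqrt\Gamma$ on the right. Equation (23) then gives the main result (4).

In real time, the time average in a single sample is $\mathsf E\,\sin(2t\mathcal E)/(2t\mathcal E)$. With $\Gamma=\ln t$, it differs from $F_{\Gamma+\sqrt\Gamma}$ by at most

$$2\big(F_{\Gamma-\sqrt\Gamma}-F_{\Gamma+\sqrt\Gamma+1}\big)+Ce^{-\sqrt\Gamma}.$$

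By (23), the disorder average of this error is $o(\Gamma^{-\theta})$. This proves (5).

We turn to the energy autocorrelation. Let $\phi_k$ and $\psi_k$ be the entries at the Majorana sites 0 and 1 of the eigenvector of $T$ for $\epsilon_k$, normalized to one on each sublattice. The standard two-fermion formula [6] is

$$G^e(\tau)=\sum_{j<k}(\phi_j\psi_k-\phi_k\psi_j)^2\,e^{-2\tau(\epsilon_j+\epsilon_k)}. \tag{25}$$

With $\nu_k=h_0\phi_k\psi_k$, Eq. (12) gives

$$\sum_k\frac{\omega^2\phi_k^2}{\omega^2+\epsilon_k^2}=\frac{1-p}{r^L},\qquad \sum_k\frac{\omega^2\psi_k^2}{\omega^2+\epsilon_k^2}=\frac{1-p}{r^R},\qquad \sum_k\frac{\nu_k\epsilon_k}{\omega^2+\epsilon_k^2}=p . \tag{26}$$

By (8), the product of the first two sums is $p(1-p)\,\omega^2/h_0^2\le\omega^2/4h_0^2$. Apply Lagrange's identity to (25), and use $e^{-2x}\le(1+x^2)^{-1}$ with $\omega=1/\tau$. This gives the first bound below, and the Cauchy–Schwarz inequality gives the second:

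$$G^e(\tau)\le\frac1{4h_0^2\tau^2},\qquad \sum_{\epsilon_k\le\omega}|\nu_k|\le\omega\quad\text{for all }\omega>0 . \tag{27}$$

Together with $G^e\le1$, the first bound proves the upper bounds in (6).

For the lower bounds fix $0<\delta<1/7$, and put $\Gamma=\ln\tau$ and $\omega_j=\tau^{-1-j\delta}$. Condition on $h_0=\tau^{-\ell}$ with $0\le\ell\le1+\delta$. Let $\mu=2$ in the bulk and $\mu=1$ at the surface, and set $m=(1+2\delta-\ell)/\mu$.

Consider the piecewise linear path that takes the values $0,\ m,\ m-1-3\delta,\ 3$ at the times $0,1,2,3$. Require that on each of the $\mu$ sides the rescaled path $B(\Gamma^2x)/\Gamma$ stays within $\delta/20$ of it for $0\le x\le3$. By Brownian scaling and the Cameron–Martin theorem, this has probability at least some $c_\delta>0$, uniformly in $\ell$ and $\tau$. For large $\tau$ we may also impose $\mathcal R_\Gamma$ and keep probability $c_\delta/2$.

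On this event, Eqs. (14) and (15) show that, for $1\le u\le2$ and $\omega=\tau^{-u}$,

$$\left|\frac1{2\Gamma}\ln\frac{1-p}{p}-f(u)\right|\le\frac\delta5,\qquad f(u)=\mu\min\{u,\ m+(u-1-3\delta)_+\}-u+\ell . \tag{28}$$

In the bulk, $f$ takes the values $\delta,-\delta,\delta$ at the frequencies $\omega_1,\omega_3,\omega_5$. For large $\tau$, therefore, $p(\omega_1)\le1/4$, $p(\omega_3)\ge3/4$ and $p(\omega_5)\le1/4$. The last formula in (26) gives

$$\frac12\le\sum_k\nu_k\Big(\frac{\epsilon_k}{\omega_3^2+\epsilon_k^2}-\frac{\epsilon_k}{\omega_1^2+\epsilon_k^2}\Big).$$

The bracket lies between $0$ and $\min\{1/(2\omega_3),\ \omega_1^2/\epsilon_k^3\}$. By (27) and integration by parts, the modes with $\epsilon_k>1/\tau$ contribute at most $\frac32\tau^{-2\delta}$. Among the modes with $\epsilon_k\le1/\tau$, the positive $\nu_k$ thus sum to at least $\omega_3/2$. The same argument for $p(\omega_5)-p(\omega_3)\le-1/2$ shows that the negative ones sum to at most $-\omega_5/2$. Since $h_0^2(\phi_j\psi_k-\phi_k\psi_j)^2\ge-4\nu_j\nu_k$, Eq. (25) yields

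$$h_0^2G^e(\tau)\ge e^{-4}\omega_3\omega_5=e^{-4}\tau^{-2-8\delta}.$$

At the surface $h_0\psi_k=\epsilon_k\phi_k$, so $h_0^2$ times the prefactor in (25) is $\phi_j^2\phi_k^2(\epsilon_j-\epsilon_k)^2$. Here $f\ge0$ at $\omega_1$, and $f=-\delta$ at $\omega_3$ and $\omega_7$. The first sum in (26) is now $w=1-p$, and for large $\tau$ it obeys

$$w(\omega_1)\ge\tau^{-\delta/2},\qquad w(\omega_3)\le\tau^{-\delta},\qquad w(\omega_7)\ge\tau^{-3\delta}.$$

Modes above $1/\tau$ contribute at most $\tau^{-2\delta}$ to $w(\omega_1)$, and modes below $\omega_3$ have total weight $\sum\phi_k^2\le2w(\omega_3)$. So the window $[\omega_3,1/\tau]$ has weight at least $\tau^{-\delta}$. Modes above $\omega_3/2$ contribute at most $4\tau^{-8\delta}$ to $w(\omega_7)$, so the weight below $\omega_3/2$ is at least $\tau^{-4\delta}$. Pairs with one mode in each of these two ranges give

$$h_0^2G^e(\tau)\ge\tfrac14e^{-4}\tau^{-2-11\delta}.$$

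In both geometries, then, the average of $h_0^2G^e$ at any fixed $h_0\ge\tau^{-1-\delta}$ is at least $c_\delta'\,\tau^{-2-11\delta}$, with $c_\delta'>0$. As $\delta$ is arbitrary, this proves the first formula in (6). It also proves the second for $\kappa\ge2$, because $h_0\le1$. For $\kappa<2$ we keep only the fields $\tau^{-1-\delta}\le h_0\le\tau^{-1}$. They have probability $\tau^{-\kappa+o(1)}$ and satisfy $h_0^{-2}\ge\tau^2$, which completes the proof of (6).

In particular, the $\sigma^z$ autocorrelation has $\eta_e=\eta_e^s=2$ for the binary distribution and $\eta_e=\eta_e^s=1$ for the uniform one. The values 2.2 and 2.5 of Ref. [4] are thus effective exponents. Universality holds for the energy $h_0\sigma_0^z$, but it fails for $\sigma_0^z$ when weak fields are frequent enough.

In summary, the logarithmic decay of bulk spin correlations with the golden-mean exponent is a theorem for the microscopic chain, with a finite and nonzero amplitude. The exponent is the same for all positive moments, which confirms that rare samples with correlations of order one dominate the average. We have not computed the amplitudes $A_q$, resolved the logarithmic factors in (6), or treated the average surface spin function, which is a one-fermion problem. The sum rule (9) assumes neither criticality nor randomness, so it should also be useful in the Griffiths phases and for aperiodic chains.

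---

[1] B. M. McCoy, E. Barouch and D. B. Abraham, Phys. Rev. A **4**, 2331 (1971); H. W. Capel and J. H. H. Perk, Physica A **87**, 211 (1977).

[2] B. M. McCoy and T. T. Wu, Phys. Rev. **176**, 631 (1968).

[3] D. S. Fisher, Phys. Rev. Lett. **69**, 534 (1992); Phys. Rev. B **51**, 6411 (1995).

[4] H. Rieger and F. Iglói, Europhys. Lett. **39**, 135 (1997), cond-mat/9704152.

[5] J. Kisker and A. P. Young, cond-mat/9807025.

[6] F. Iglói, R. Juhász and H. Rieger, cond-mat/9811369. Our (25) is their Eq. (2.10), with excitation energies $2\epsilon_k$.

[7] O. Motrunich, K. Damle and D. A. Huse, Phys. Rev. B **63**, 134424 (2001).

[8] F. Iglói and H. Rieger, Phys. Rev. B **57**, 11404 (1998).

[9] P. Le Doussal, C. Monthus and D. S. Fisher, Phys. Rev. E **59**, 4795 (1999).

[10] D. Cheliotis, Ann. Probab. **33**, 1760 (2005); A. Devulder, Ann. Inst. H. Poincaré Probab. Statist. **52**, 1076 (2016).

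[11] A. Bovier and A. Faggionato, Ann. Probab. **36**, 198 (2008); D. Markovic and H. Schulz-Baldes, arXiv:2609.28688.

[12] F. Comets, G. Giacomin and R. L. Greenblatt, arXiv:1712.09373; G. Giacomin and R. L. Greenblatt, ALEA **19**, 701 (2022); O. Collin, G. Giacomin and Y. Hu, *The random field Ising chain domain-wall structure in the large interaction limit*. The comparison of a Riccati recursion with a functional of random-walk extrema, as in (15), has precedents in this line of work.

[13] D. Chelkak, C. Hongler and R. Mahfouf, arXiv:1904.09168.

[14] E. Lieb, T. Schultz and D. Mattis, Ann. Phys. (N.Y.) **16**, 407 (1961).

[15] P. Fendley, J. Phys. A **52**, 335002 (2019); S. J. Elman, A. Chapman and S. T. Flammia, Commun. Math. Phys. **388**, 969 (2021). The operator (10) and the relation of $W^\dagger W$ to a hard-core partition function are taken from these works. We have not found the consequence (9) in the literature.

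[16] E. H. Lieb and D. W. Robinson, Commun. Math. Phys. **28**, 251 (1972).

[17] R. Durrett, *Probability: Theory and Examples*, 5th ed. (Cambridge University Press, 2019), Chap. 8. For a centered step law $\pi$, the interval $(x,x')$ with $x<0<x'$ has law proportional to $(x'-x)\,\pi(dx)\,\pi(dx')$. An atom of $\pi$ at zero corresponds to a step of zero duration.

[18] H. M. Taylor, Ann. Probab. **3**, 234 (1975).

[19] R. B. Griffiths, J. Math. Phys. **8**, 478 (1967); D. G. Kelly and S. Sherman, J. Math. Phys. **9**, 466 (1968).
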